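\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\h}{\mathfrak h}
\newcommand{\bh}{\bar{\mathfrak h}}
\newcommand{\sE}{\mathsf E}
\newcommand{\sP}{\mathsf P}
\newcommand{\sF}{\mathsf F}
\newcommand{\Rup}{\R^4_\uparrow}

\begin{document}

\title{Line defects in the KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the stochastic heat equation with multiplicative white noise and a bounded integrable potential $V(x)$. This is the continuum counterpart of an exclusion process with one slow or fast bond. We prove that every potential with positive integral, however small, strictly increases the growth rate, which solves the slow bond problem for the KPZ equation. We also prove that every nonpositive potential, however large, disappears in the long-time limit. That limit remains the directed landscape, so a finite barrier never becomes a Dirichlet wall. Finally, we show that no potential has a third behaviour: whenever the growth rate is unchanged, the limit is the directed landscape. Unlike a boundary, a defect line therefore has no critical regime. The proofs rest on a renormalization inequality for potentials in the directed landscape.
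\end{abstract}

\maketitle

\section{Introduction}

\subsection{Exclusion processes with one special particle}
The facilitated exclusion process is a lattice gas in which only particles with an occupied neighbour can move. In one dimension, the gaps between consecutive particles of its active phase evolve as a simple exclusion process. The jumps of a given particle become the exchanges across a given bond, and a rightmost particle becomes a reservoir. Barraquand, Blondel and Simon \cite{BBS} proved that, under weak asymmetry, this one particle changes the continuum limit. The Hopf--Cole transform converges to the stochastic heat equation on a half-line with a Dirichlet wall.

It is natural to ask what a single special particle does when it sits in the bulk. In terms of the gaps, a particle with modified rates is a slow or a fast bond, whose effect on the current is the subject of the slow bond problem of Janowsky and Lebowitz \cite{JL}. We study this question for the continuum equation. The particle system serves only as motivation.

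\subsection{KPZ equation with a line defect}
Let $\xi$ be a space-time white noise and let $V:\R\to\R$ be bounded and integrable. We consider
\begin{equation}\label{eq:SHE}
\partial_t Z=\tfrac12\partial_{xx}Z+V(x)Z+Z\xi .
\end{equation}
Then $\log Z$ is the Hopf--Cole solution of the Kardar--Parisi--Zhang (KPZ) equation with source term $V$. It is also the free energy of a directed polymer which collects the reward $V$ near a line. For $V=0$, $\log Z$ grows like $-t/24$, with fluctuations of order $t^{1/3}$ \cite{ACQ}.

Without noise, a potential with positive integral creates a bound state, and a compactly supported barrier of any height acts at large times as a Dirichlet wall. With noise, the polymer wanders over distances $t^{2/3}$ and spends a time of order $t^{1/3}$ near the line. The reward is then of the same order as the fluctuations, so the defect is a marginal perturbation. Renormalization arguments \cite{TL,BK,HN,KL} predict that it is marginally relevant when attractive, and marginally irrelevant when repulsive. For the slow bond, simulations have instead suggested a positive threshold \cite{HTN}.

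\subsection{Main results}
We prove both predictions for \eqref{eq:SHE}, together with a statement that covers all potentials.

If $\int V>0$, the growth rate is strictly larger than $-1/24$, and the polymer is pinned to the line (Theorem~\ref{thm:attr}).

If $V\le 0$, the potential changes $\log Z$ by $o(t^{1/3})$ (Theorem~\ref{thm:rep}). The fluctuations are Tracy--Widom GUE even for a polymer which starts and ends inside the barrier.

For an arbitrary potential, either the growth rate is larger than $-1/24$, or the scaling limit is the same directed landscape as for $V=0$ (Theorem~\ref{thm:dich}). This applies in particular exactly at a depinning threshold.

\subsection{Comparison with previous literature on walls and defect lines}
On a half-line with Robin parameter $A$, the fluctuations at the wall are Tracy--Widom GSE for $A>-1/2$, GOE for $A=-1/2$, and Gaussian for $A<-1/2$ \cite{IMS}. The Dirichlet equation of \cite{BBS} is the case $A=\infty$, for which GSE fluctuations were derived in \cite{GLD}. The critical window gives rise to a one-parameter family of half-space directed landscapes \cite{DZ}. Our results show that none of this structure survives when the line can be crossed at a finite cost.

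The closest earlier work is that of Basu, Sidoravicius and Sly \cite{BSS}. They proved that an arbitrarily weak attractive line changes the time constant of Poissonian and exponential last passage percolation, which solves the slow bond problem for TASEP. We take two ideas from them: the position of the line is randomized, and an optimal path is improved locally at many scales. Sarkar, Sly and Zhang \cite{SSZ} showed that the resulting transition for TASEP has infinite order. For lattice polymers at high temperature, Alexander and Y{\i}ld{\i}r{\i}m \cite{AY} obtained pinning above a threshold, which in the scaling of \eqref{eq:SHE} corresponds to a large enough reward. We are not aware of an earlier proof of pinning by arbitrarily weak defects at positive temperature, nor of an analogue of Theorems~\ref{thm:rep} and~\ref{thm:dich} in any model.

The new step is to carry out the local improvement in the directed landscape, where scale invariance is exact. A single improvement then gives an inequality between two values of the coupling constant, valid for both signs, and convexity replaces the summation over scales. The main external inputs are Wu's convergence theorem \cite{Wu} and the description of the environment around a geodesic by Dauvergne, Sarkar and Vir\'ag \cite{DSV}.

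\subsection{Outline of the paper}
Section~\ref{s:models} defines the models and states the results that we quote. Section~\ref{s:results} contains the main theorems. We study potentials in the directed landscape in Section~\ref{s:land}, and prove two estimates on \eqref{eq:SHE} in Section~\ref{s:tech}. Theorems~\ref{thm:attr} and~\ref{thm:rep} are proved in Section~\ref{s:proofs}, and Theorem~\ref{thm:dich} in Section~\ref{s:general}.

\section{Models and scaling}\label{s:models}

Space-time points are written $p=(x,s)$ and $q=(y,t)$, and $\Rup$ is the set of pairs $(p;q)$ with $s<t$. The symbol $o_\P(1)$ denotes a quantity which tends to $0$ in probability.

\subsection{Stochastic heat equation with a potential}
Let $Z(p;q)$ be the fundamental solution of \eqref{eq:SHE} for $V=0$. We recall from \cite{AKQ,AJRS} that $Z$ is continuous and positive on $\Rup$ and satisfies the Chapman--Kolmogorov equation. Its law is translation invariant, and its restrictions to disjoint time intervals are independent. It is the transition kernel of a random measure $\sP^{p,q}$ on continuous paths $X$ from $p$ to $q$, called the polymer measure. We write $\sE^{p,q}$ for the corresponding expectation, and $\E$ for the expectation over the noise. The fundamental solution of \eqref{eq:SHE} is
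\[
Z^V(p;q)=Z(p;q)\,\sE^{p,q}\Big[\exp\int_s^tV(X_r)\,dr\Big].
\]
It is a measurable function of the restriction of $Z$ to times in $[s,t]$, and it also satisfies the Chapman--Kolmogorov equation. The map $V\mapsto\log Z^V$ is nondecreasing and convex, and it is $(t-s)$-Lipschitz for the supremum norm.

For $v\in\R$, shear invariance states that the field $Z(x+vs,s;y+vt,t)$ has the same law as $Z(x,s;y,t)e^{-v(y-x)-v^2(t-s)/2}$. Let $\psi$ be continuous and piecewise affine on $[s,t]$, with $\psi(s)=\psi(t)=0$. Applying shear invariance on each piece gives, for any functional $F\geq0$,
\begin{equation}\label{eq:shear}
Z(p;q)\,\sE^{p,q}[F(X)]\overset{d}{=}Z(p;q)\,\sE^{p,q}\Big[F(X+\psi)\,e^{-\int\psi'dX-\frac12\int(\psi')^2}\Big].
\end{equation}

It is convenient to average the endpoints over unit intervals. We set
\[
\bar H^V(x,s;y,t)=\int_0^1\!\!\int_0^1\log Z^V(x+a,s;y+b,t)\,da\,db .
\]
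Restrict the Chapman--Kolmogorov integral to a unit interval and apply Jensen's inequality. For any point $o$ with an intermediate time, this gives
\begin{equation}\label{eq:super}
\bar H^V(p;q)\geq\bar H^V(p;o)+\bar H^V(o;q).
\end{equation}
The same holds when the two outer endpoints are not averaged. By superadditivity, the \emph{growth rate}
\begin{equation}\label{eq:F}
\sF(V)=\lim_{t\to\infty}\frac1t\,\E\bar H^V(z,0;z,t)=\sup_{t>0}\frac1t\,\E\bar H^V(z,0;z,t)
\end{equation}
exists. Adding a step of duration $1$ at each end shows that it does not depend on $z$, and that $\liminf_t t^{-1}\E\log Z^V(0,0;0,t)\geq\sF(V)$.

\subsection{Directed landscape}
The directed landscape $\cL$ \cite{DOV} is a random continuous function on $\Rup$ such that
\[
\cL(x,s;y,t)=\max_{z}\big\{\cL(x,s;z,r)+\cL(z,r;y,t)\big\},\qquad s<r<t.
\]
Its restrictions to disjoint time intervals are independent. For $z,r\in\R$ and $\eps>0$, the field
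\[
\cL_{z,r,\eps}(x,s;y,t)=\eps^{-1}\cL(z+\eps^2x,r+\eps^3s;z+\eps^2y,r+\eps^3t)
\]
has the law of $\cL$. The variable $\cL(0,0;0,1)$ has the GUE Tracy--Widom law. If $m$ denotes its mean, then
\begin{equation}\label{eq:meanL}
\E\cL(x,s;y,t)=m(t-s)^{1/3}-\frac{(y-x)^2}{t-s}.
\end{equation}
The length $\|\pi\|$ of a continuous path $\pi:[s,t]\to\R$ is the infimum of $\sum_i\cL(\pi(r_{i-1}),r_{i-1};\pi(r_i),r_i)$ over all partitions of $[s,t]$. It is additive under concatenation. A path from $p$ to $q$ is a geodesic if its length is $\cL(p;q)$. We use three facts.

\smallskip
\noindent\textbf{(L1)} \cite{DOV} Almost surely every pair in $\Rup$ is joined by a geodesic. For a fixed pair, the geodesic is almost surely unique. Almost surely, the geodesics on a given time interval with endpoints in a compact set form a compact set for the uniform topology. Moreover, geodesics with endpoints in a bounded set are uniformly close to straight segments when their duration tends to $0$. The last two properties follow from the bound on $\cL+(y-x)^2/(t-s)$ in \cite[Corollary 10.7]{DOV}.

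\smallskip
\noindent\textbf{(L2)} \cite{BGH} Almost surely there are $x,y\in\R$ and two geodesics $\gamma_1,\gamma_2$ from $(x,0)$ to $(y,1)$ such that $\gamma_1<\gamma_2$ on $(0,1)$.

\smallskip
\noindent\textbf{(L3)} \cite{DSV} Let $\gamma$ be the geodesic between two fixed points, and let $r$ be an interior time. There are random variables $z_\eps$, independent of the restriction of $\cL$ to $[r,r+\eps^3]$, such that as $\eps\to0$,
\begin{equation}\label{eq:local}
\Big(\cL_{z_\eps,r,\eps}\big|_{[0,1]},\ \frac{\gamma(r)-z_\eps}{\eps^2},\ \frac{\gamma(r+\eps^3)-z_\eps}{\eps^2}\Big)\Longrightarrow(\ell,\Gamma_0,\Gamma_1).
\end{equation}
Here $\ell$ is a directed landscape on the time interval $[0,1]$, and $(\Gamma_0,\Gamma_1)$ is the almost surely unique maximizer of
\[
\Psi(x,y)=B(x)-R(x)+\ell(x,0;y,1)-B(y)-R(y).
\]
The process $B$ is a two-sided Brownian motion, $R$ is a two-sided Bessel-3 process, and $B,R,\ell$ are independent. For two distinct times $r$, the triples \eqref{eq:local} converge jointly to independent copies of the limit.

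\smallskip
It is enough to know (L3) for the geodesic from $(0,0)$ to $(0,1)$. The general case follows from the symmetries of $\cL$, since a fixed shear becomes a shear of slope $O(\eps)$ after rescaling.

\subsection{Long-time scaling}
Let $a_T=(T/2)^{1/3}$ and $b_T=2^{1/3}T^{2/3}$, so that $a_Tb_T=T$. Define
\[
\h^V_T(x,s;y,t)=a_T^{-1}\Big(\log Z^V(b_Tx,Ts;b_Ty,Tt)+\frac{T(t-s)}{24}\Big).
\]
We define $\bh_T^V$ in the same way from $\bar H^V$, and we omit the superscript when $V=0$. In terms of the rescaled path $x_r=X_{Tr}/b_T$, we have $\h_T^V=\h_T[V_T]$, where
\[
\h_T[W]=\h_T+a_T^{-1}\log\sE\Big[\exp\Big(a_T\int_s^tW(x_r)\,dr\Big)\Big],\qquad V_T(x)=b_TV(b_Tx).
\]
The averaged version is denoted by $\bh_T[W]$. Note that $\int V_T=\int V$, which expresses the marginality of the defect. We use two facts about the equation without potential.

\smallskip
\noindent\textbf{(K1)} \cite{Wu} As $T\to\infty$, $\h_T$ converges in law to $\cL$, uniformly on compact subsets of $\Rup$.

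\smallskip
\noindent\textbf{(K2)} The family $\{\h_T(0,0;0,1)\}_{T\geq1}$ is uniformly integrable, by the tail bounds of \cite{CG1,CG2}. With (K1) and shear invariance, this gives $\E\h_T(x,s;y,t)\to\E\cL(x,s;y,t)$, locally uniformly in $x$ and $y$. In particular $\sF(0)=-1/24$.

\section{Main results and strategy of the proof}\label{s:results}

\subsection{Main theorems}
Throughout, $V$ is bounded and integrable, and $\theta=\int_\R V$.

\begin{theorem}\label{thm:attr}
If $\theta>0$, then $\sF(V)>-1/24$.
\end{theorem}

\begin{theorem}\label{thm:rep}
If $V\leq0$, then for every $(p;q)\in\Rup$,
\[
\lim_{T\to\infty}\E\big|\h_T^V(p;q)-\h_T(p;q)\big|=0,
\]
and the same holds for $\bh_T^V-\bh_T$. Consequently $\h^V_T$ converges to the directed landscape in finite-dimensional distributions. In particular, $(T/2)^{-1/3}(\log Z^V(0,0;0,T)+T/24)$ converges to the GUE Tracy--Widom law.
\end{theorem}

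\begin{theorem}\label{thm:dich}
For every $V$ we have $\sF(V)\geq-1/24$. If $\sF(V)=-1/24$, then $\bh_T^V(p;q)-\bh_T(p;q)\to0$ in probability for every $(p;q)\in\Rup$. In that case $\bh_T^V$ converges to the directed landscape in finite-dimensional distributions.
\end{theorem}

\begin{remark}
Let $\sE^V$ be the expectation for the polymer from $(0,0)$ to $(0,t)$ with potential $V$. Jensen's inequality gives $\log Z^V-\log Z\leq\sE^V\int_0^tV(X_r)dr$. Hence, when $\sF(V)>-1/24$, the mean reward collected by the polymer grows linearly in $t$. When $V\le0$, the mean of $\int_0^t|V(X_r)|dr$ is $o(t^{1/3})$.
\end{remark}

\begin{remark}
The growth rate is continuous for the supremum norm. Along a continuous family of potentials, such as a well of increasing depth next to a high barrier, Theorem~\ref{thm:dich} therefore applies at the depinning threshold itself. On the half-line, this is the point where GOE fluctuations appear.
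\end{remark}

\begin{remark}
Our proof gives no rate. In particular we do not obtain the predicted essential singularity of $\sF(V)+1/24$ as $\theta\downarrow0$. We also do not treat ASEP with a slow bond, for which we lack convexity in the defect.
\end{remark}

The three theorems derive from a statement about the landscape. Fix $(p;q)\in\Rup$. For a bounded continuous function $W$, let
\begin{equation}\label{eq:LW}
\cL^W(p;q)=\sup_\pi\Big\{\|\pi\|+\int_s^tW(\pi(r))\,dr\Big\},\qquad\Delta(W)=\cL^W(p;q)-\cL(p;q),
\end{equation}
where $\pi$ ranges over continuous paths from $p$ to $q$. The map $\Delta$ is convex and nondecreasing, with $\Delta(0)=0$. If $\gamma$ is the geodesic from $p$ to $q$, then $\Delta(W)\geq\int W(\gamma)$. Fix a smooth even probability density $U$ supported in $[-1,1]$, and set $U_{w,z}(x)=w^{-1}U((x-z)/w)$.

\begin{theorem}\label{thm:land}
For every $(p;q)\in\Rup$, the following hold.
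\begin{enumerate}
\item[(i)] If $\lambda>0$, then $\sup_{w>0,\,z\in\R}\E\Delta(\lambda U_{w,z})=+\infty$.
\item[(ii)] If $\lambda<0$, then $\int_\R\E|\Delta(\lambda U_{w,z})|\,dz\to0$ as $w\to0$.
\end{enumerate}
\end{theorem}

\subsection{Strategy of the proof}
\begin{enumerate}
\item Place a thin defect of strength $\lambda$ at a random position with density $\varphi$. A path chosen without knowledge of this position feels on average the potential $\lambda\varphi$. Once the position is known, the path can be rerouted locally wherever it has a nearly optimal alternative. This raises the effective strength to $\lambda+\kappa$, where by scale invariance $\kappa>0$ depends only on $\lambda$. Theorem~\ref{thm:land} then follows by convexity (Section~\ref{s:land}).
\item By convexity again, the free energy with a microscopic defect at a random position is at least the free energy with the averaged potential. The latter is asymptotically bounded below by $\cL^{\theta\varphi}$ (Section~\ref{s:tech}). This gives Theorems~\ref{thm:attr} and~\ref{thm:rep}.
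\item By Theorem~\ref{thm:rep}, the effect of any potential is asymptotically nonnegative. If it does not vanish, it provides the landscape with a periodic array of shortcuts. The argument of step (1) turns these into an attractive potential, which pins the path (Section~\ref{s:general}).
\end{enumerate}

\section{Potentials in the directed landscape: proof of Theorem \ref{thm:land}}\label{s:land}

\subsection{Polygonal paths}
A \emph{polygonal path} from $p$ to $q$ is a concatenation of finitely many geodesics, called its pieces, whose intermediate endpoints are rational. These paths are indexed by a deterministic countable set, and the geodesic from $p$ to $q$ is one of them.

\begin{lemma}\label{lem:poly}
Let $W$ be bounded and continuous. Almost surely, the supremum in \eqref{eq:LW} can be restricted to polygonal paths, and $(x,y)\mapsto\cL^W(x,0;y,1)$ is lower semicontinuous.
\end{lemma}

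\begin{proof}
Let $\pi$ have finite length. Take a fine partition with rational interior times, and at these times take rational points very close to $\pi$. By the definition of length and the continuity of $\cL$, the corresponding polygonal path has length at least $\|\pi\|-o(1)$. By (L1) it is uniformly close to $\pi$. This proves the first claim.

Now let $\pi$ go from $(x,0)$ to $(y,1)$. Keep $\pi$ on $[\eta,1-\eta]$, and join it by geodesics to $(x',0)$ and $(y',1)$. As $(x',y')\to(x,y)$, the length of the new path converges to a value which is at least $\|\pi\|$. The integral of $W$ changes by at most $4\eta\|W\|_\infty$. Letting $\eta\to0$ proves the second claim.
\end{proof}

\subsection{Averaging along geodesics}

\begin{definition}
A \emph{rule} is a measurable function $g(\ell;x,y)\geq0$ of a landscape $\ell$ on the time interval $[0,1]$ and of two real numbers. We require that it be almost surely lower semicontinuous in $(x,y)$, and that it not be almost surely identically zero.
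\end{definition}

One should think of $g$ as the bonus that a defect at the origin offers to a path which enters the time interval at $x$ and leaves it at $y$. Given a rule $g$, a polygonal path $\pi$, a position $z\in\R$ and a time offset $u\in[0,1)$, set
\[
S_\eps(\pi,z,u)=\sum_r\eps\,g\Big(\cL_{z,r,\eps}\big|_{[0,1]};\ \frac{\pi(r)-z}{\eps^2},\ \frac{\pi(r+\eps^3)-z}{\eps^2}\Big).
\]
The sum runs over those $r\in\eps^3(u+\mathbb Z)$ for which $[r,r+\eps^3]$ lies in the time interval of one piece of $\pi$. For $\lambda\in\R$, define
\begin{equation}\label{eq:M}
M_\eps(z,u)=\sup_{\pi}\Big\{\|\pi\|+\lambda\int_s^tU_{\eps^2,z}(\pi(r))\,dr+S_\eps(\pi,z,u)\Big\},
\end{equation}
where $\pi$ ranges over polygonal paths from $p$ to $q$.

\begin{proposition}\label{prop:avg}
For every rule $g$ there is $\kappa>0$ with the following property. For all $(p;q)\in\Rup$, all $\lambda\in\R$, and every continuous compactly supported probability density $\varphi$,
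\[
\liminf_{\eps\to0}\int_0^1\!du\int_\R\!dz\,\varphi(z)\,\E\big[M_\eps(z,u)-\cL(p;q)\big]\ \geq\ \E\Delta\big((\lambda+\kappa)\varphi\big).
\]
\end{proposition}

\begin{proof}
By lower semicontinuity, there are a bounded open box $O\subset\R^2$, a number $\delta>0$, and a Borel set $\mathcal E$ of landscapes with positive probability, such that $g(\ell;\cdot)\geq\delta$ on $O$ for $\ell\in\mathcal E$. Let $\chi:\R^2\to[0,1]$ be continuous, nonzero and supported in $O$. Write $\tau_z\ell(x,s;y,t)=\ell(x+z,s;y+z,t)$, and define
\[
\mathsf y(\ell;x,y)=\int_\R\mathbf 1_{\mathcal E}(\tau_z\ell)\,\chi(x-z,y-z)\,dz,\qquad c=\E\,\mathsf y(\ell;\Gamma_0,\Gamma_1),
\]
with $(\ell,\Gamma_0,\Gamma_1)$ as in (L3). The function $\mathsf y$ is bounded. We will prove the proposition with $\kappa=\delta c$.

\smallskip
\emph{Step 1: $c>0$.} Since $\P(\tau_z\ell\in\mathcal E)>0$ for every $z$, it suffices to show that, given $\ell$, the law of $(\Gamma_0,\Gamma_1)$ charges every nonempty open set. Such a set contains a box $I\times J$, where $I$ and $J$ are disjoint open intervals which do not contain $0$. Choose $x_0\in I$, $y_0\in J$, and a smooth function $f$ supported in $I\cup J$ such that
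\[
0\leq f\leq f(x_0)=1\ \text{ on }I,\qquad -1=f(y_0)\leq f\leq0\ \text{ on }J.
\]
Replacing $B$ by $B+Kf$ increases $\Psi$ by $2K$ at $(x_0,y_0)$, and by at most $K$ outside $I\times J$. The new maximizer therefore lies in $I\times J$ whenever $K>\max\Psi-\Psi(x_0,y_0)$. For almost every $\ell$, this has positive conditional probability when $K$ is large. By the Cameron--Martin theorem, $B+Kf$ and $B$ have equivalent laws. Hence $\P((\Gamma_0,\Gamma_1)\in I\times J\mid\ell)>0$.

\smallskip
\emph{Step 2: a law of large numbers.} Let $\gamma$ be the geodesic between two fixed points, with time interval $[r_0,r_1]$. Let $Y_\eps(r)$ be the value of $\mathsf y$ at the triple in \eqref{eq:local} for $r\le r_1-\eps^3$, and $0$ for larger $r$. Since $\mathsf y(\tau_z\ell;x-z,y-z)=\mathsf y(\ell;x,y)$, this value does not depend on the centring $z_\eps$. We claim that for interior times $r\neq r'$,
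\begin{equation}\label{eq:moments}
\E Y_\eps(r)\to c,\qquad\E\big[Y_\eps(r)Y_\eps(r')\big]\to c^2.
\end{equation}
If $\mathbf 1_{\mathcal E}$ is replaced by a continuous function $e$ with values in $[0,1]$, then $\mathsf y$ becomes continuous and the analogous limits follow from (L3). On the event where the second coordinate of the triple is at most $K$ in absolute value, this replacement changes $Y_\eps(r)$ by at most
\[
\int_{|z|\leq K+C}\big|\mathbf 1_{\mathcal E}-e\big|\big(\tau_z\cL_{z_\eps,r,\eps}|_{[0,1]}\big)\,dz ,
\]
where $C$ depends only on $O$. The centring is independent of the landscape on $[r,r+\eps^3]$. So the mean of this integral is $2(K+C)\,\E|\mathbf 1_{\mathcal E}(\ell)-e(\ell)|$ for every $\eps$, which can be made arbitrarily small by the choice of $e$. The second coordinate is tight, and \eqref{eq:moments} follows.

By dominated convergence, $\int_IY_\eps(r)dr\to c|I|$ in $L^2$ for every interval $I\subset[r_0,r_1]$. The variables $Y_\eps$ are uniformly bounded and $r\mapsto\varphi(\gamma(r))$ is continuous. Therefore
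\begin{equation}\label{eq:LLN}
\int_{r_0}^{r_1}\varphi(\gamma(r))\,Y_\eps(r)\,dr=c\int_{r_0}^{r_1}\varphi(\gamma(r))\,dr+o_\P(1).
\end{equation}

\emph{Step 3: conclusion.} Fix a polygonal path $\pi$, and bound $g$ below by $\delta\mathbf 1_{\mathcal E}\chi$. Only positions with $|z-\pi(r)|\leq C\eps^2$ contribute to this bound. After the change of variables $z\to\eps^2z$, the integral against $\varphi(z)dz$ of the term of $S_\eps$ indexed by $r$ is thus at least
\[
\delta\eps^3\big(\varphi(\pi(r))-o(1)\big)Y_\eps(r),
\]
with a deterministic $o(1)$. Averaging over $u$ turns the sum over $r$ into $\eps^{-3}\int dr$. Applying \eqref{eq:LLN} to each piece of $\pi$, we obtain
\[
\int_0^1\!du\int\!dz\,\varphi(z)\,S_\eps(\pi,z,u)\geq\kappa\int_s^t\varphi(\pi(r))\,dr-o_\P(1).
\]
Also, $\int\varphi(z)U_{\eps^2,z}\,dz$ converges uniformly to $\varphi$. Let $A_\eps=\int_0^1du\int dz\,\varphi(z)[M_\eps(z,u)-\cL(p;q)]$. For each polygonal path $\pi$ we have shown that
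\[
A_\eps\geq\|\pi\|+(\lambda+\kappa)\int_s^t\varphi(\pi(r))\,dr-\cL(p;q)-o_\P(1).
\]
The same bound holds for the maximum over finitely many polygonal paths. Choosing the geodesic in \eqref{eq:M} also shows that $A_\eps\geq-|\lambda|(t-s)\|\varphi\|_\infty$. We may thus apply Fatou's lemma, and then increase the finite family to the set of all polygonal paths. Monotone convergence and Lemma~\ref{lem:poly} give $\liminf\E A_\eps\geq\E\Delta((\lambda+\kappa)\varphi)$.
\end{proof}

\subsection{The gain from rerouting}

\begin{lemma}\label{lem:rule}
For every $\lambda\neq0$, the function
\[
g_\lambda(\ell;x,y)=\ell^{\lambda U}(x,0;y,1)-\ell(x,0;y,1)-\max_\gamma\,\lambda\!\int_0^1U(\gamma(r))\,dr
\]
is a rule. Here $\ell^{\lambda U}$ is defined as in \eqref{eq:LW}, and the maximum is over geodesics from $(x,0)$ to $(y,1)$.
\end{lemma}

\begin{proof}
Clearly $g_\lambda\geq0$. By the compactness in (L1), the maximum is attained and is upper semicontinuous in $(x,y)$. With Lemma~\ref{lem:poly}, this shows that $g_\lambda$ is lower semicontinuous.

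Suppose that $g_\lambda$ is almost surely identically zero. By translation invariance, the following then holds almost surely: for all rational $x,y,z$, the unique geodesic from $(x,0)$ to $(y,1)$ attains $\ell^{\lambda U_{1,z}}(x,0;y,1)$.

Take $x,y,\gamma_1,\gamma_2$ as in (L2), and rational endpoints converging to $(x,y)$. Along a subsequence, their geodesics converge uniformly to a geodesic $\gamma_*$ from $(x,0)$ to $(y,1)$. By lower semicontinuity, $\gamma_*$ attains $\ell^{\lambda U_{1,z}}(x,0;y,1)$ for all rational $z$. The three geodesics have the same length, so
\[
\lambda\int_0^1U(\gamma_i(r)-z)\,dr\leq\lambda\int_0^1U(\gamma_*(r)-z)\,dr,\qquad i=1,2.
\]
By continuity this holds for all real $z$. Both sides have integral $\lambda$ over $z$, so equality holds everywhere. Multiplying by $z$ and integrating gives $\int\gamma_1=\int\gamma_*=\int\gamma_2$. This contradicts $\gamma_1<\gamma_2$.
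\end{proof}

\subsection{Proof of Theorem \ref{thm:land}}
Let $\lambda\neq0$ and use the rule $g_\lambda$. Under the scaling which defines $\cL_{z,r,\eps}$, the potential $\lambda U_{\eps^2,z}$ becomes $\lambda U$. On each time interval appearing in $S_\eps$, replace $\pi$ by a path with the same endpoints which is nearly optimal for this potential. This shows that $\cL^{\lambda U_{\eps^2,z}}(p;q)\geq M_\eps(z,u)$. Proposition~\ref{prop:avg} then provides $\kappa=\kappa(\lambda)>0$ such that
\begin{equation}\label{eq:RG}
\liminf_{w\to0}\int_\R\varphi(z)\,\E\Delta(\lambda U_{w,z})\,dz\geq\E\Delta\big((\lambda+\kappa)\varphi\big)
\end{equation}
for every continuous compactly supported probability density $\varphi$. This is the renormalization inequality.

\smallskip
(i) Let $\lambda>0$, and let $\Lambda(\lambda)$ be the supremum in the statement. It is positive, since $\Delta(W)\geq\int W(\gamma)$. Apply \eqref{eq:RG} with $\varphi=U_{w_0,z_0}$ and take the supremum over $w_0$ and $z_0$. Using convexity and $\Delta(0)=0$, we get
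\[
\Lambda(\lambda)\geq\Lambda(\lambda+\kappa)\geq\frac{\lambda+\kappa}{\lambda}\,\Lambda(\lambda).
\]
Hence $\Lambda(\lambda)=+\infty$.

\smallskip
(ii) For $\lambda\leq0$, set
\[
\Lambda(\lambda,w)=\int_\R\E\Delta(\lambda U_{w,z})\,dz\in[\lambda(t-s),0],\qquad\Lambda^*(\lambda)=\sup_{w>0}\Lambda(\lambda,w).
\]
The function $\Lambda^*$ is convex and nondecreasing, and it tends to $0$ as $\lambda\uparrow0$. Fix $\lambda<0$ and $w_0>0$. Decreasing $\kappa$ if necessary, we may assume that $\lambda+\kappa<0$. We have $\Lambda(\lambda,w)=\int\alpha_w(z_0)\,dz_0$, where
\[
\alpha_w(z_0)=\int U_{w_0,z_0}(z)\,\E\Delta(\lambda U_{w,z})\,dz\ \geq\ \alpha'_w(z_0):=\lambda\,\E\int_s^t\!\!\int U_{w_0,z_0}(z)\,U_{w,z}(\gamma(r))\,dz\,dr .
\]
The functions $\alpha'_w$ have integral $\lambda(t-s)$, and they converge pointwise as $w\to0$ to a function with the same integral. Fatou's lemma for $\alpha_w-\alpha'_w$, together with \eqref{eq:RG}, gives $\liminf_{w\to0}\Lambda(\lambda,w)\geq\Lambda(\lambda+\kappa,w_0)$. Since $w_0$ is arbitrary,
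\begin{equation}\label{eq:flat}
\Lambda^*(\lambda)\geq\liminf_{w\to0}\Lambda(\lambda,w)\geq\Lambda^*(\lambda+\kappa).
\end{equation}
The right derivative of the nondecreasing convex function $\Lambda^*$ therefore vanishes at every $\lambda<0$. So $\Lambda^*$ is constant on $(-\infty,0)$, and this constant is $0$. By \eqref{eq:flat}, $\Lambda(\lambda,w)\to0$ as $w\to0$. Since $\Delta(\lambda U_{w,z})\leq0$, this proves (ii). \qed

\section{Intermediate technical results}\label{s:tech}

\subsection{A uniform bound on the cost of the defect}

\begin{lemma}\label{lem:unif}
There is $C=C(\|V\|_1,\|V\|_\infty)$ such that for all $x,y\in\R$ and $t>0$,
\[
\E\log Z^V(x,0;y,t)\geq\E\log Z(x,0;y,t)-C(1+t^{1/3}).
\]
\end{lemma}

\begin{proof}
We may assume $t\geq2$. Let $\psi$ be the piecewise affine interpolation of $r\mapsto\min(r,t-r)^{2/3}$ at the times $k$ and $t-k$, for integers $0\leq k\leq t/2$. Then
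\[
\int_0^t(\psi')^2\leq Ct^{1/3},\qquad\int_1^{t-1}\frac{dr}{\psi(r)}\leq Ct^{1/3}.
\]
Apply \eqref{eq:shear} with $z\psi$, for $z\in[-1,1]$. We get $\E\log Z^V=\E\log Z+\E\log\sE[e^{Y_z}]$, where
\[
Y_z=\int_0^tV(X_r+z\psi(r))\,dr-z\int_0^t\psi'dX-\frac{z^2}2\int_0^t(\psi')^2 .
\]
By H\"older's inequality, the average of $\log\sE[e^{Y_z}]$ over $z$ is at least $\log\sE[\exp(\frac12\int_{-1}^1Y_z\,dz)]$. The term linear in $z$ averages to zero. For every path, it follows that
\[
\frac12\int_{-1}^1Y_z\,dz\geq-2\|V\|_\infty-\int_1^{t-1}\frac{\|V\|_1}{2\psi(r)}\,dr-\frac16\int_0^t(\psi')^2\geq-C(1+t^{1/3}).\qedhere
\]
\end{proof}

Together with (K2), the lemma shows that $\sF(V)\geq-1/24$, which is the first assertion of Theorem~\ref{thm:dich}.

\subsection{Comparison with the landscape}
We write $V_{T,z}=V_T(\cdot-z)$ for the rescaled defect placed at $z$. By translation invariance, $\bh_T[V_{T,z}](x,s;y,t)$ has the law of $\bh^V_T(x-z,s;y-z,t)$.

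\begin{proposition}\label{prop:transfer}
For every $(p;q)\in\Rup$ and every continuous compactly supported probability density $\varphi$,
\[
\liminf_{T\to\infty}\int_\R\varphi(z)\,\E\big[\bh_T[V_{T,z}](p;q)-\bh_T(p;q)\big]\,dz\geq\E\Delta(\theta\varphi).
\]
\end{proposition}

\begin{proof}
By convexity, $\int\varphi(z)\bh_T[V_{T,z}]\,dz\geq\bh_T[\varphi*V_T]$. Moreover, $\varphi*V_T$ converges uniformly to $W=\theta\varphi$. It thus suffices to prove
\begin{equation}\label{eq:goal}
\liminf_{T\to\infty}\E\big[\bh_T[W](p;q)-\bh_T(p;q)\big]\geq\E\Delta(W).
\end{equation}
Take any sequence $T\to\infty$. By (K1) and Skorokhod's theorem, we may assume that $\h_T\to\cL$ almost surely, uniformly on compact sets.

We first show that the polymer follows the geodesic $\gamma$ from $p$ to $q$. Let $p_T\to p$ and $q_T\to q$ be deterministic points with times $s$ and $t$, and fix $r\in(s,t)$. Under the rescaled polymer measure from $p_T$ to $q_T$, the position $x_r$ has density
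\[
v\mapsto b_T\exp\Big(a_T\big[\h_T(p_T;v,r)+\h_T(v,r;q_T)-\h_T(p_T;q_T)\big]\Big).
\]
The bracket converges locally uniformly to a continuous function of $v$. By uniqueness of the geodesic, this function is negative except at $v=\gamma(r)$. So the mass of any compact set which avoids $\gamma(r)$ tends to $0$.

To control large values of $v$, let $\bar x_r$ be the position at time $r$ of the straight segment from $p_T$ to $q_T$. Let $\psi$ be the tent function for which $\int\psi'dX=\pm a_T(x_r-\bar x_r)$. It satisfies $\int(\psi')^2=O(a_T)$. By \eqref{eq:shear} with $F=e^{\int\psi'dX}$, the variable $Z\,\sE[F]$ has the law of $Ze^{\frac12\int(\psi')^2}$. Since $\h_T(p_T;q_T)$ is tight, so are the two variables $a_T^{-1}\log\sE[e^{\pm a_T(x_r-\bar x_r)}]$. Hence
\[
\sP(|x_r-\bar x_r|>K)\leq2e^{a_T(N_T-K)}
\]
for a tight family $N_T$. We conclude that $\sE[W(x_r)]\to W(\gamma(r))$ in probability.

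By Jensen's inequality, $\h_T[W]\geq\h_T+\int_s^t\sE[W(x_r)]\,dr$. Averaging over the endpoints and using bounded convergence, we get
\[
\bh_T[W](p;q)\geq\cL(p;q)+\int_s^tW(\gamma(r))\,dr-o_\P(1).
\]
Apply this to each piece of a polygonal path $\pi$ and use \eqref{eq:super}. This gives
\[
\bh_T[W](p;q)-\bh_T(p;q)\geq\|\pi\|+\int_s^tW(\pi(r))\,dr-\cL(p;q)-o_\P(1).
\]
The left side is at least $-(t-s)\|W\|_\infty$. As in Step 3 of Proposition~\ref{prop:avg}, Fatou's lemma, monotone convergence and Lemma~\ref{lem:poly} give \eqref{eq:goal}.
\end{proof}

\section{Attractive and repulsive defects: proofs of Theorems \ref{thm:attr} and \ref{thm:rep}}\label{s:proofs}

\subsection{Proof of Theorem \ref{thm:attr}}
By the second expression in \eqref{eq:F} and translation invariance,
\begin{equation}\label{eq:cert}
\E\,\bh_T[V_{T,z}](0,0;0,t)>0\ \text{ for some }T,z,t\quad\Longrightarrow\quad\sF(V)>-\frac1{24}.
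\end{equation}
Take $p=(0,0)$ and $q=(0,1)$. Since $\theta>0$, Theorem~\ref{thm:land}(i) provides $\varphi=U_{w,z_0}$ such that $\E\Delta(\theta\varphi)>-m$. By Proposition~\ref{prop:transfer} and (K2),
\[
\liminf_{T\to\infty}\int\varphi(z)\,\E\,\bh_T[V_{T,z}](p;q)\,dz\geq m+\E\Delta(\theta\varphi)>0.
\]
So the hypothesis of \eqref{eq:cert} holds. \qed

\subsection{Proof of Theorem \ref{thm:rep}}
Let $V\leq0$. We may assume that $\theta<0$. Fix $(p;q)$ and $0<\delta<(t-s)/2$. Let $p'$ and $q'$ be the points of the straight segment from $p$ to $q$ at times $s+\delta$ and $t-\delta$.

We first treat the middle segment, for a well-chosen position of the defect. Set
\[
d_T(z)=\E\big[\bh_T(p';q')-\bh_T[V_{T,z}](p';q')\big]\geq0.
\]
By Lemma~\ref{lem:unif}, $d_T$ is bounded uniformly in $z$ and $T\geq1$. For $w\leq1$,
\[
\int_{-1}^1d_T(z)\,dz\leq\int_{-2}^2dz_0\int_\R U_{w,z_0}(z)\,d_T(z)\,dz .
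\]
Apply the reverse Fatou lemma and Proposition~\ref{prop:transfer} for the pair $(p';q')$. We get
\[
\limsup_{T\to\infty}\int_{-1}^1d_T(z)\,dz\leq\int_\R\E|\Delta(\theta U_{w,z_0})|\,dz_0 .
\]
By Theorem~\ref{thm:land}(ii), the right side tends to $0$ as $w\to0$. Hence there are points $z_T\to0$ with $d_T(z_T)\to0$. Let $p_T'$ and $q_T'$ be obtained from $p'$ and $q'$ by a spatial shift of $-z_T$. By translation invariance and (K2),
\[
\E\,\bh_T^V(p_T';q_T')\to\E\cL(p';q').
\]

Now let $p_T\to p$ and $q_T\to q$ be any points with times $s$ and $t$. Bound $\h_T^V(p_T;q_T)$ below by superadditivity, passing through the averaged points $p_T'$ and $q_T'$. For the two outer segments, use Lemma~\ref{lem:unif} and (K2). This gives
\[
\liminf_{T\to\infty}\E\h_T^V(p_T;q_T)\geq\E\cL(p;p')+\E\cL(p';q')+\E\cL(q';q)-C\delta^{1/3}.
\]
By \eqref{eq:meanL}, the right side tends to $\E\cL(p;q)$ as $\delta\to0$. Since $\h_T^V\leq\h_T$, it follows from (K2) that
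\[
\E|\h_T^V(p_T;q_T)-\h_T(p_T;q_T)|\to0.
\]
The sequences $p_T$ and $q_T$ were arbitrary, so the same holds after averaging the endpoints. The remaining assertions follow from (K1). \qed

\section{General potentials: proof of Theorem \ref{thm:dich}}\label{s:general}

Assume that $\bh_T^V(p;q)-\bh_T(p;q)$ does not tend to $0$ in probability, for some $p=(x_0,s)$ and $q=(y_0,t)$. We must show that $\sF(V)>-1/24$.

Since $V\geq\min(V,0)$, Theorem~\ref{thm:rep} and translation invariance give, for every $(p';q')\in\Rup$ and $z\in\R$,
\begin{equation}\label{eq:neg}
\E\Big[\big(\bh_T(p';q')-\bh_T[V_{T,z}](p';q')\big)_+\Big]\to0.
\end{equation}

\subsection{The defect as a shortcut}
Let $D_T=\min\{1,\bh^V_T(p;q)-\bh_T(p;q)\}$. This variable depends only on the noise between times $Ts$ and $Tt$. By \eqref{eq:neg} and our assumption, there is a sequence $T_j\to\infty$ along which
\[
\big(\h_{T_j}|_{[s,t]},\,D_{T_j}\big)\Longrightarrow\big(\cL|_{[s,t]},\,D\big),\qquad0\leq D\leq1,\quad\P(D>0)>0.
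\]
Write $\E[D\mid\cL|_{[s,t]}]=\beta(\cL)$, where $\beta\geq0$ is a Borel function of the restriction to $[s,t]$. As $\eta\downarrow0$,
\[
\cL(x_0,s-\eta;p)+\cL(p;q)+\beta(\cL)+\cL(q;y_0,t+\eta)-\cL(x_0,s-\eta;y_0,t+\eta)
\]
converges to $\beta(\cL)$ in probability. We fix $\eta$ so that this quantity is positive with positive probability.

Multiplying all the $T_j$ by a constant amounts to applying the scaling symmetry of the landscape to all the fields, and multiplies $D$ by a constant. After such a change and a time shift, we may assume that $[s-\eta,t+\eta]=[0,1]$. Then
\[
g(\ell;x,y)=\big[\ell(x,0;p)+\ell(p;q)+\beta(\ell)+\ell(q;y,1)-\ell(x,0;y,1)\big]_+
\]
is a rule. Let $\kappa>0$ be the constant which Proposition~\ref{prop:avg} associates with it.

\subsection{A landscape with periodic shortcuts}
Fix an integer $n\geq1$, a position $z\in\R$ and an offset $u\in[0,1)$. Write $o=(0,0)$ and $o_n=(0,n)$. For each integer $i$ such that $[u+i,u+i+1]\subset[0,n]$, let
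\[
p_i=p+(z,u+i),\qquad q_i=q+(z,u+i),\qquad\beta_i=\beta(\cL_{z,u+i,1}).
\]
Define
\begin{equation}\label{eq:short}
\mathcal M_n(z,u)=\max_{i_1<\dots<i_k}\Big\{\cL(o;p_{i_1})+\sum_{l=1}^k\big[\cL(p_{i_l};q_{i_l})+\beta_{i_l}+\cL(q_{i_l};p_{i_{l+1}})\big]\Big\}.
\end{equation}
Here $p_{i_{k+1}}$ stands for $o_n$, and the empty choice has value $\cL(o;o_n)$.

\begin{lemma}\label{lem:shortpin}
There exist $n$, $z$ and $u$ such that $\E\mathcal M_n(z,u)>0$.
\end{lemma}

\begin{proof}
Let $\pi$ be a path from $o$ to $o_n$, and let
\[
g_i=g\big(\cL_{z,u+i,1}|_{[0,1]};\,\pi(u+i)-z,\,\pi(u+i+1)-z\big).
\]
In \eqref{eq:short}, choose the indices $i$ with $g_i>0$. The reverse triangle inequality then gives $\mathcal M_n(z,u)\geq\|\pi\|+\sum_ig_i$.

Rescale the landscape so that $[0,n]$ becomes $[0,1]$, and put $\eps=n^{-1/3}$. The last inequality says that $\eps\mathcal M_n(\eps^{-2}z,u)$ is at least the quantity $M_\eps(z,u)$ of \eqref{eq:M} for the rescaled landscape, with $\lambda=0$ and endpoints $(0,0)$ and $(0,1)$. By Theorem~\ref{thm:land}(i), choose $\varphi$ such that $\E\Delta(\kappa\varphi)>-m$. Proposition~\ref{prop:avg} yields
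\[
\liminf_{n\to\infty}\int_0^1\!du\int\!dz\,\varphi(z)\,\eps\,\E\mathcal M_n(\eps^{-2}z,u)\geq m+\E\Delta(\kappa\varphi)>0.\qedhere
\]
\end{proof}

\subsection{Conclusion}
Fix $n,z,u$ as in Lemma~\ref{lem:shortpin}, and consider the equation with the defect placed at $z$. Let $D_{j,i}$ be the translate of $D_{T_j}$ which corresponds to the pair $(p_i;q_i)$, so that
\[
\bh_{T_j}[V_{T_j,z}](p_i;q_i)\geq\bh_{T_j}(p_i;q_i)+D_{j,i}.
\]
Let $\mathcal N_j$ be the expression \eqref{eq:short} with $\cL$ replaced by $\bh_{T_j}$ and $\beta_i$ by $D_{j,i}$. It involves finitely many segments, all with deterministic endpoints. By \eqref{eq:super} and \eqref{eq:neg},
\begin{equation}\label{eq:last}
\E\,\bh_{T_j}[V_{T_j,z}](o;o_n)\geq\E\mathcal N_j-o(1).
\end{equation}

Along a subsequence, $(\h_{T_j},(D_{j,i})_i)$ converges in law to some $(\cL,(D_i)_i)$. For each $i$, consider the pair formed by $D_i$ and the restriction of $\cL$ to the times between $p_i$ and $q_i$. It is distributed as a translate of $(D,\cL|_{[s,t]})$. It is also independent of the restrictions of $\cL$ to earlier and later times, because this holds before the limit. The three restrictions determine $\cL$, by the composition rule. Hence $\E[D_i\mid\cL]=\beta_i$.

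The variables $\mathcal N_j-\bh_{T_j}(o;o_n)$ are nonnegative. They converge in law to $\mathcal N-\cL(o;o_n)$, where $\mathcal N$ is the expression \eqref{eq:short} with $D_i$ in place of $\beta_i$. Fatou's lemma, (K2) and the conditional Jensen inequality give
\[
\liminf_j\E\mathcal N_j\geq\E\mathcal N\geq\E\mathcal M_n(z,u)>0 .
\]
By \eqref{eq:last} and \eqref{eq:cert}, we obtain $\sF(V)>-1/24$.

We have shown that if $\sF(V)=-1/24$, then $\bh_T^V-\bh_T\to0$ in probability at every point of $\Rup$. Convergence to the directed landscape then follows from (K1). \qed

\end{document}
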